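\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hyp}{\mathbb{H}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Wh}{Wh}

\title{The Finite Groups That Act Pseudofreely on Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
R.~S.~Kulkarni and A.~L.~Edmonds restricted the finite groups that can act pseudofreely on a sphere. Here these groups are determined. In dimensions at least $3$ they are the groups that act freely on some sphere, together with the periodic groups of twice odd order in which $2$ has odd order modulo $p$ for every dihedral subgroup of order $2p$. For each of the additional groups we find all dimensions in which it acts, and decide whether the action can be locally linear or, outside dimension $4$, smooth. The dihedral case corrects a published nonexistence theorem.
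\end{abstract}
\maketitle

\section{Introduction}

Which finite groups act on a sphere so that every nontrivial element has only isolated fixed points? Such actions are called \emph{pseudofree}. For free actions the answer is due to Milnor \cite{Milnor} and Madsen, Thomas and Wall \cite{MTW}: the group must be \emph{periodic} (all abelian subgroups are cyclic) and contain at most one involution, and these conditions suffice. We give the corresponding answer for pseudofree actions.

Actions are by homeomorphisms unless more is said. Following \cite{Edmonds}, a pseudofree action is \emph{tame} if every point has a disk neighborhood preserved by its isotropy group. We write $C_k$ for the cyclic group of order $k$ and $D_k$ for the dihedral group of order $2k$, with $D_1=C_2$.

Kulkarni \cite{Kulkarni} proved that a group acting pseudofreely and preserving orientation on $S^n$, with $n>2$ even, either fixes two points or is $D_k$ with $k$ odd. He asked whether the second case occurs. Edmonds \cite{Edmonds} excluded it for tame actions when $n\equiv0\bmod4$, and conjectured that it never occurs. He also showed that a group acting locally linearly and pseudofreely, with some element reversing orientation, is dihedral or periodic, but left open which of these groups act. Hambleton \cite{Hambleton} then stated that $D_p$, $p$ an odd prime, has no locally linear pseudofree action on a sphere of dimension greater than $2$. That would leave only the groups that act freely. The statement turns out to hold for some primes and to fail for others.

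Call a finite group \emph{exceptional} if it is periodic of twice odd order, has more than one involution, and $2$ has odd multiplicative order modulo every odd prime $p$ for which it contains $D_p$. The primes allowed are $7,23,31,47,71,73,\dots$, and include all $p\equiv7\bmod 8$. The cohomological period of an exceptional group is divisible by $4$.

\begin{thm}\label{thm:main}
Let $G$ be a finite group.
\begin{enumerate}[a.]
\item $G$ acts pseudofreely on some sphere of dimension at least $3$ if and only if $G$ acts freely on some sphere or is exceptional.
\item An exceptional group $G$ acts pseudofreely on $S^n$, $n\ge3$, if and only if $n$ is a multiple of the period of $G$, or $G$ is dihedral and $n\equiv2\bmod4$. It then acts tamely.
\item In each of these dimensions the action can be chosen locally linear if and only if every subgroup of order $pq$, with $p,q$ odd primes, is cyclic. For $n\ne4$ it can then be chosen smooth on the standard sphere.
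\end{enumerate}
\end{thm}

For example, the group $C_7\rtimes C_{18}$, where $C_{18}$ maps onto $\operatorname{Aut}(C_7)$, acts smoothly and pseudofreely on $S^{12}$. The affine group $C_7\rtimes C_6$ acts pseudofreely on $S^{12}$, but has no locally linear pseudofree action on any sphere. Neither group acts freely on a sphere.

Theorem \ref{thm:main} combines \cite{MTW} with the next three results. The first contains Edmonds' nonexistence theorem and needs no hypothesis on the singular points.

\begin{thm}\label{thm:nonexistence}
If $G$ acts pseudofreely on $S^n$, $n\ge3$, then $G$ is periodic. If $G$ has more than one involution, then it is exceptional and one of the following holds.
\begin{enumerate}[a.]
\item $G$ is dihedral and preserves orientation, and $n\equiv2\bmod4$.
\item The subgroup $H$ of index $2$ fixes two points, the involutions interchange them and reverse orientation, and the period of $G$ divides $n$.
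\end{enumerate}
If the action is locally linear, the subgroups of odd order $pq$ are cyclic in both cases.
\end{thm}

\begin{thm}\label{thm:existence}
If $k\geq 3$ is odd and $2$ has odd order modulo $k$, then $D_k$ acts smoothly and pseudofreely, preserving orientation, on the standard $S^n$ for all $n\equiv2\bmod4$.
\end{thm}

This answers Kulkarni's question and disproves Edmonds' conjecture. It also contradicts \cite[Theorem A]{Hambleton}, already for $D_7$ on $S^6$. For $n\equiv2\bmod4$ the proof given there is a reduction to the necessity part of \cite[Theorem 7.11]{HP}, for a representation with one sign summand, so the conflict extends to that case of the earlier theorem. We do not identify the step of \cite{HP} that is responsible, and we use neither paper.

\begin{thm}\label{thm:reversing}
Let $G$ be exceptional and let $n$ be a positive multiple of its period. Then $G$ acts tamely and pseudofreely on $S^n$. If all subgroups of odd order $pq$ are cyclic, the action can be chosen locally linear, and smooth on the standard sphere if $n\ne4$.
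\end{thm}

Call a representation \emph{free} if the group acts freely on its unit sphere.

\begin{cor}\label{cor:smooth}
A nontrivial finite group acts smoothly and pseudofreely, but not freely, on some sphere of dimension at least $3$ if and only if it has a free representation, or is exceptional with all subgroups of odd order $pq$ cyclic. The same holds for locally linear actions.
\end{cor}

Two matters are not settled here. One is smoothness on $S^4$. The other is the exact list of dimensions for groups with at most one involution, which includes the spherical space form problem in the period dimension; see \cite{Madsen} and, for pseudofree examples on $S^4$, \cite{CKS}.

Our obstructions are versions of Lee's semicharacteristic \cite{Lee} and of the Browder--Livesay quadratic form \cite{BL}. The constructions use surgery over a classifying space, as in Kreck \cite{Kreck}. The passage from subgroups to the whole group follows the strategy of \cite{MTW, Madsen}.

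\section{Proof of Theorem \ref{thm:nonexistence}}

Manifolds in this section are topological. Two standard facts take the place of local linearity. First, in a pseudofree action on a compact manifold, an element $g\ne1$ has exactly $L(g)$ fixed points, where $L(g)$ is the Lefschetz number. Indeed the manifold is an equivariant ENR, so \cite[\S\S5.2--5.3]{tD} applies. Second, topological transversality holds in all dimensions \cite[Chapter 9]{FQ}. Thus unoriented bordism of free $\Gamma$-manifolds is the value on $B\Gamma$ of a homology theory, whose coefficients have exponent $2$. Also, an isolated singular point has arbitrarily small neighborhoods that are compact manifolds, invariant under its isotropy group, with equivariantly bicollared boundary.

Fix an odd prime $p$, and write $D=D_p=C\rtimes T$ with $C=C_p$ and $T=\langle t\rangle$.

\begin{prop}\label{prop:dihedral}
Suppose $D$ acts pseudofreely on a closed manifold $M$ with the mod $2$ homology of $S^n$, $n\ge3$. Then $n$ is even, $t$ interchanges the two fixed points of $C$, and $2$ has odd order modulo $p$.
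\end{prop}

A \emph{cobordism} of closed pseudofree $D$-manifolds will be a compact $D$-manifold whose singular set is a properly embedded compact $1$-manifold. Put $X^\sharp=D\times_TX$.

\begin{lem}\label{lem:cobordism}
Suppose the singular orbits of a closed pseudofree $D$-manifold $X$ can be matched in pairs having equivariantly homeomorphic neighborhoods. Then $X$ is cobordant to $X^\sharp$. If $C$ acts freely on $X$, it can be taken to act freely on the cobordism.
\end{lem}

\begin{proof}
Suppose first that $X$ is free. Since $BT\to BD$ is a mod $2$ homology equivalence, $X$ is freely cobordant to $Y^\sharp$ for a free $T$-manifold $Y$. As a $T$-manifold, $Y^\sharp$ consists of $Y$ and copies of $T\times Y$. These copies bound, because $Y$ bounds the mapping cylinder of $Y\to Y/T$. So $X$ and $Y$ are cobordant over $T$, and $X\sim Y^\sharp\sim X^\sharp$.

In general, let $N$ be an invariant compact manifold neighborhood of an orbit, identified with a neighborhood of its partner. Attach $N\times I$ to $X\times I$ along these two copies of $N$ in $X\times1$. Doing this for each pair gives a cobordism to a free manifold $X_1$. Then $X\sim X_1\sim X_1^\sharp\sim X^\sharp$.
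\end{proof}

Let $F=\F_2(\zeta)$, where $\zeta$ is a primitive $p$th root of unity. Write $H^*(X)_\eta$ for the $\eta$-eigenspace of a fixed generator of $C$ on $H^*(X;F)$, and $\chi_\eta(X)$ for its Euler characteristic. These Euler characteristics can be computed in characteristic zero, so they agree for all $\eta\ne1$. For a compact manifold with $X^C$ finite, the Lefschetz formula gives
\begin{equation}\label{eq:euler}
\chi_1(X)-\chi_\zeta(X)=|X^C|,\qquad \chi(X)=|X^C|+p\chi_\zeta(X).
\end{equation}
On a $D$-manifold, the pairing $\langle u\cup t^*v,[X]\rangle$ gives Poincar\'e--Lefschetz duality within each eigenspace.

Let $T$ act freely on a manifold $Y$, and let $u\in H^l_c(Y;\F_2)$. Pulling back Steenrod's external square along $y\mapsto(y,ty)$ gives a natural class $P(u)\in H^{2l}_c(Y/T;\F_2)$. Its lift to $Y$ is $u\cup t^*u$, and $P(u+v)-P(u)-P(v)$ is the transfer of $u\cup t^*v$.

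\begin{lem}\label{lem:parity}
Let $W$ be a compact $D$-manifold of dimension $2l\ge4$, with $W^C$ finite and $\dim W^T\le1$. Then
\[
s(\partial W):=\sum_{i<l}\bigl(\dim H^i(\partial W)_1+\dim H^i(\partial W)_\zeta\bigr)\equiv|W^C|\pmod2.
\]
\end{lem}

\begin{proof}
The exact sequence of the pair and duality give
\[
\sum_{i<l}\dim H^i(\partial W)_\eta\equiv\chi_\eta(W)+r_\eta\pmod 2,
\]
where $r_\eta$ is the rank of the form $\langle u\cup t^*v,[W]\rangle$ on $H^l(W,\partial W)_\eta$. Since $l\ge2$, every $u\in H^l(W,\partial W;\F_2)$ comes from $H^l_c(\operatorname{int}W-W^T;\F_2)$. There $u\cup t^*u$ is lifted from the base of a double covering, so it evaluates to zero. The form is therefore alternating and $r_\eta$ is even. Now apply \eqref{eq:euler}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dihedral}]
The cohomology of $X^\sharp$ is free over $F[C]$, so $s(X^\sharp)$ is always even. If $n$ were odd, $C$ would act freely. The singular orbits of $M\sqcup M^\sharp$ would then match in pairs, and the two lemmas would make $s(M)$ even. But $s(M)=1$. So $n=2l$, and $C$ has two fixed points $x,y$.

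Suppose $t$ fixes $x$, and let $N$ be a small invariant manifold neighborhood of $x$. Lemma \ref{lem:parity}, applied to $N$, shows that $s(\partial N)$ is odd. Applied to a free cobordism from $\partial N$ to $(\partial N)^\sharp$, it shows that $s(\partial N)$ is even. Hence $tx=y$.

Suppose finally that $2$ has even order modulo $p$. Then $F$ has an involution with $\bar\zeta=\zeta^{-1}$; let $F_0$ be its fixed field. For a closed pseudofree $D$-manifold $X^{2l}$ we have $H^l(X;\F_2)=H^l_c(X-X^T;\F_2)$. Evaluation of $P(u)$ therefore defines a $t$-invariant quadratic form $Q$ on this group, with polarization $\langle u\cup t^*v,[X]\rangle$. Extend $Q$ to $F$ coefficients and restrict it to
\[
V(X)=\{u\in H^l(X)_\zeta: t^*u=\bar u\}.
\]
By Galois descent, $V(X)$ is a nonsingular quadratic space over $F_0$ with $V(X)\otimes_{F_0}F=H^l(X)_\zeta$.

If $X$ bounds a cobordism $W$, then $V(X)$ is hyperbolic. Indeed, each class in $H^l(W;\F_2)$ comes from $H^l_c(W-W^T;\F_2)$, so $Q$ vanishes on its restriction to $X$ by naturality of $P$. The image of $H^l(W)_\zeta$ is thus totally singular. It has half the dimension of $H^l(X)_\zeta$ and is invariant under $u\mapsto t^*\bar u$.

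Let $N$ be a small $C$-invariant manifold neighborhood of $x$. Since $p$ is odd and $\partial N$ bounds, $\partial N$ bounds a free $C$-manifold. The union of that manifold with $N$ is a closed $C$-manifold $Z$ with one fixed point. Lemma \ref{lem:cobordism} applies to
\[
X=M\sqcup M^\sharp\sqcup(D\times_CZ),
\]
so $X\sqcup X^\sharp$ bounds. Apart from copies of $M$, which have no middle cohomology, this manifold is $D\times_CZ'$ with $Z'=Z\sqcup(C\times Z)$. Hence $V(D\times_CZ')$ is hyperbolic.

Restriction to $Z'$ identifies this space with $H^l(Z')_\zeta$, and $Q$ with the nonsingular hermitian form $\langle z\cup\bar z,[Z']\rangle$. It is therefore a sum of $r$ copies of the norm form of $F/F_0$, where $r=\dim H^l(Z')_\zeta$. By duality and \eqref{eq:euler},
\[
r\equiv\chi_\zeta(Z')=\chi_\zeta(Z)+\chi(Z)=1+(p+1)\chi_\zeta(Z)\equiv1\pmod2.
\]
The norm form is anisotropic and has Arf invariant $1$. So the sum is not hyperbolic, a contradiction.
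\end{proof}

\begin{proof}[Completion of Proof of Theorem \ref{thm:nonexistence}]
Suppose $G$ contains $C_q\times C_q$, $q$ prime. Borel's formula \cite[Chapter XIII]{Borel} reads $n-r=\sum(r_i-r)$, where $r,r_i\in\{-1,0\}$ are the dimensions of the spheres fixed by this group and by its $q+1$ subgroups of order $q$. For $q=2$ it gives $n\le2$. For odd $q$ all $r_i$ equal $r$, since a group of odd order cannot interchange two points, and it gives $n=r$. Hence $G$ is periodic. In particular its Sylow $2$-subgroups are cyclic or generalized quaternion, and all involutions are conjugate.

Next let $n$ be even, and suppose the orientation-preserving subgroup $G^+$ is nontrivial. Every nontrivial element of $G^+$ has two fixed points. Count the singular orbits of $G^+$ as for a rotation group of $S^2$ (compare \cite{Kulkarni}). Either $G^+$ fixes two points, or there are three orbits. In the latter case the isotropy orders are $(2,2,k)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$, and $|G^+|=2k$, $12$, $24$ or $60$.

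Suppose there are three orbits, and let $\langle u\rangle$ be an isotropy group of order $2$. The centralizer of $u$ in $G^+$ permutes the two fixed points of $u$, so it is cyclic of order at most $4$. An element of order $4$ in it would fix those points, so its order is $2$. As $u$ is central in a Sylow subgroup, $4\nmid|G^+|$. Thus the type is $(2,2,k)$ with $k$ odd. Conjugation by $u$ fixes no nontrivial element of the subgroup of order $k$, so it inverts that subgroup, and $G^+=D_k$. Moreover $G=G^+$. Otherwise an element of order $4$ would permute the two fixed points $x,y$ of $C_k$, and its square would fix them.

The free action of $C_k$ on $S^n-\{x,y\}\simeq S^{n-1}$ has as $k$-invariant a generator of $H^n(C_k;\Z)$. The involution $u$ acts by $(-1)^{n/2}$ on this group and by $-1$ on $H_{n-1}(S^n-\{x,y\})$. Naturality forces $n\equiv2\bmod4$.

Now let $G$ have more than one involution. Two of them generate a dihedral group of twice odd order, so $G$ contains some $D_p$. Proposition \ref{prop:dihedral} shows that $n$ is even and gives the condition on every such $p$. If $G^+$ has three singular orbits we are in case (a). Otherwise $G^+$ fixes two points, which the involutions interchange. Then $H=G^+$ has odd order and index $2$. The involutions have Lefschetz number $0$, so $G$ acts freely on the complement of the two points, and its period divides $n$. Finally, in a locally linear action the subgroup of index $2$ has a free representation at a fixed point, so its subgroups of order $pq$ are cyclic \cite[\S5.3]{Wolf}.
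\end{proof}

\section{Proof of Theorem \ref{thm:existence}}

We give the construction in a form that also serves for Theorem \ref{thm:reversing}. Let $n=2l\ge4$.

\subsection{Framed manifolds}
Let $\tau=V^+-V^-$ be a virtual real representation of a finite group $\Gamma$, and put $w=\det\tau$. A \emph{$\tau$-framing} of a smooth $\Gamma$-manifold $X$ is an equivariant bundle isomorphism
\[
TX\oplus V^-\oplus\R^i\cong V^+\oplus\R^j,
\]
up to homotopy and addition of trivial summands. The bordism groups $\Omega_*(\Gamma;\tau)$ of free framed manifolds are twisted framed bordism groups of $B\Gamma$. Multiplication by a $\Gamma$-set with $m$ elements acts as $m$ on the $E^2$ term of the Atiyah--Hirzebruch spectral sequence. It is therefore invertible at every prime not dividing $m$. We call this the \emph{transfer property}.

A \emph{framed $\Gamma$-manifold with cones} is obtained from a compact free framed $n$-manifold, whose boundary components are homotopy spheres, by coning each boundary component. We call these components the \emph{links}. Equivariant framed surgery on spheres of dimension less than $l$, away from the cones, makes such a manifold $M$ $(l-1)$-connected. The framing then assigns to each class in $K(M)=H_l(M;\Z)$ a regular homotopy class of framed immersed spheres in the free part. So $K(M)$ carries Wall's $(-1)^l$-quadratic form $(\lambda,\mu)$ over $\Z\Gamma$, with involution $\bar g=w(g)g^{-1}$ \cite[Chapters 1 and 5]{WallBook}. It is nonsingular by Poincar\'e duality in $M$.

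Write $\Hyp(L)$ for the hyperbolic form on a module $L$. Call $K$ \emph{stably trivial} if $K\perp\Hyp(L)\cong\Hyp(L')$ with $L$ and $L'$ free. We use two standard facts.

\begin{enumerate}[(S1)]
\item If $K(M)$ is stably trivial, equivariant framed surgery away from the cones turns $M$ into a homotopy sphere \cite[Chapter 5]{WallBook}. For $n=4$ the surgery is topological, and uses Freedman's embedding theorem for finite fundamental groups \cite{FQ}.
\item If $M$ is framed bordant to a sphere, relative to the cones and through a free bordism, then $K(M)$ is stably trivial; compare \cite[\S4]{Kreck}.
\end{enumerate}

For (S2), make the bordism $(l-1)$-connected and eliminate all handles except those of index $l$ and $l+1$. The middle level arises from either end by surgeries on trivial $(l-1)$-spheres. Each orbit of surgeries adds a hyperbolic plane, since $\mu$ vanishes on a belt sphere.

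\subsection{Forms over dihedral groups}
Let $D=D_b=C_b\rtimes T$ with $b\ge1$ odd, and let $\sigma$ be the sign character. Take $w=1$ if $l$ is odd and $w=\sigma$ if $l$ is even. Write $\Z_p$ for the $p$-adic integers and $K_p=K\otimes\Z_p$. Put
\[
e=1-\frac1b\sum_{g\in C_b}g\in\Z_2D.
\]
Then $(1-e)\Z_2D\cong\Z_2T$. The ring $e\Z_2D$ is a product of $2\times2$ matrix rings over discrete valuation rings, each preserved by the involution.

\begin{lem}\label{lem:forms}
Let $K$ be a nonsingular $(-1)^l$-quadratic form on a finitely generated projective $\Z D$-module. If $K|_T$ is stably trivial and $eK_2$ is hyperbolic, then $K$ is stably trivial.
\end{lem}

\begin{proof}
By Swan's theorem $K$ is locally free. Its rank is even, as one sees on restricting to $T$. The restriction of $eK_2$ to $T$ is hyperbolic on a projective, hence free, $\Z_2T$-module. The restriction of $(1-e)K_2$ is that same form scaled by a unit of $\Z_2$. So after stabilizing $K$ we may assume that $(1-e)K_2$ is hyperbolic. Let $2s$ be the rank of $K$, and put $K'=\Hyp((\Z D)^s)$. By the structure of $e\Z_2D$ we have $K_2\cong K'_2$.

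Over $\Q D$, and over $\Z_pD$ for $p$ odd, the form is determined by $\lambda$ modulo the radical. The semisimple quotient consists of two copies of the prime field, for the characters $1$ and $\sigma$, and of $2\times2$ matrix algebras over fields. If $l$ is odd, the involution is orthogonal on every factor. If $l$ is even, it interchanges the first two factors and is the symplectic involution $g\mapsto\det(g)g^{-1}$ on the others. On each invariant factor, therefore, our forms correspond under Morita equivalence to alternating forms. In all cases a nonsingular form is determined by its module. Hence $K\otimes\Q\cong K'\otimes\Q$, and $K_p\cong K'_p$ for all $p$.

Regard $K$ as a lattice in $K'\otimes\Q$, and let $\mathbf U$ be the isometry group of this rational form. It is a product of symplectic groups over real number fields, with an additional factor $GL_{2s}$ over $\Q$ when $l$ is even. Let $\mathcal U_p\subset\mathbf U(\Q_p)$ be the isometry group of $(K'_p,\lambda,\mu)$. It is open, since an automorphism of $(K'_p,\lambda)$ congruent to $1$ modulo $2$ preserves $\mu$. Choose isometries $u_p\colon K'_p\to K_p$. They lie in $\mathbf U(\Q_p)$, and almost all lie in $\mathcal U_p$.

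When $l$ is even we can make the determinant of every $u_p$ on the factor $GL_{2s}$ equal to $1$. First change the rational identification so that all these determinants are units. Then note that for $a\in\Z_p^\times$ the unit $1+(a-1)(1+t)/2$ of $\Z_pT$ defines a hyperbolic automorphism in $\mathcal U_p$ of determinant $a$.

Strong approximation for symplectic and special linear groups \cite[Theorem 7.12]{PR} now gives $u\in\mathbf U(\Q)$ with $u\in u_p\mathcal U_p$ for every $p$. It carries $K'$ onto $K$. It preserves $\mu$, since it does so after every completion.
\end{proof}

\subsection{The construction}
Let $G=H\rtimes T$ be exceptional, with $T=\langle t\rangle$ and sign representation $\sigma$. Let $\tau_0$ be a virtual representation of $G$, and put $\tau=\tau_0+c(\sigma-1)$ with $c$ odd. Assume that
\begin{equation}\label{eq:T}
\tau|_T=n\sigma\ \ (l\text{ odd}),\qquad \tau|_T=(n+1)\sigma-1\ \ (l\text{ even}).
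\end{equation}
Then $w$ is as in Lemma \ref{lem:forms}. Let $S$ be the unit sphere in the $T$-representation $\tau|_T+1$, framed as the boundary of the disk.

Over $H$, a $\tau_0$-framing is the same as a $\tau$-framing. Given a $\tau_0$-framed $H$-manifold $X$, let $t_*X$ be $X$ with the action conjugated by $t$ and the framing composed with the action of $t$ on $\tau_0$. The map $[g,x]\mapsto[gt,x]$ is a $G$-diffeomorphism
\begin{equation}\label{eq:glue}
G\times_Ht_*X\longrightarrow G\times_HX
\end{equation}
preserving $\tau_0$-framings. Since $c$ is odd, it \emph{reverses} $\tau$-framings.

Suppose we are given a free $\tau_0$-framed $H$-manifold $\Sigma$ which nonequivariantly bounds a framed $n$-disk, and which satisfies $[t_*\Sigma]=[\Sigma]$ in $\Omega_{n-1}(H;\tau_0)$. Call $\Sigma$ \emph{linear} if this disk is an equivariantly framed representation disk, isomorphic to its image under $t_*$. If $l$ is odd, assume that $G$ is dihedral and $\Sigma$ is linear.

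\begin{prop}\label{prop:construction}
There is an $(l-1)$-connected $\tau$-framed $G$-manifold with cones $M$ having the following properties.
\begin{enumerate}[a.]
\item It has one singular orbit with isotropy group $H$ and link $\Sigma$. If $l$ is odd it also has two linear singular orbits with isotropy group $T$. There are no others.
\item $K(M)$ is projective, and is stably trivial over every subgroup $D\cong D_b$ containing $T$.
\item If $\Sigma$ is linear, the action is smooth and $M$ is nonequivariantly a framed boundary.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the manifold.} By the transfer property $[\Sigma]$ has odd order, say $2j+1$. So there is a framed $H$-manifold with cones $Z$ having $j+1$ links $\Sigma$ and $j$ links $t_*\Sigma$. Filling the links with framed disks and forgetting the action gives a class in the finite group $\pi_n^s$. By adding $H\times Y$, for a suitable closed framed manifold $Y$, we make this class have odd order. If $\Sigma$ is linear, all the links are isomorphic, and we make the class zero by taking an odd number of copies of $Z$ and increasing $j$. We then make $Z$ $(l-1)$-connected.

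As a framed $T$-manifold, $G\times_TS$ consists of copies of $T\times S^n$, which bound, and an odd number $a=|C_H(t)|$ of copies of $S$. If $l$ is odd then $a=1$, and we put $m=1$. If $l$ is even then $S$ is free, and $\Omega_n(T;\tau)$ is a finite $2$-group because $w|_T\ne1$. In that case choose $m>0$ with $ma[S]=[S]$. Let
\[
M'=(G\times_HZ)\sqcup m(G\times_TS).
\]
Remove the cones on $2j$ orbits of links in $G\times_HZ$, and glue these orbits in pairs by \eqref{eq:glue}. The result is framed and has the singular orbits listed in (a). Make it $(l-1)$-connected and call it $M$. The gluings are framed $0$-surgeries at points where $T$ acts freely. So $M$ is framed bordant to $M'$ as a $T$-manifold, relative to the fixed points of $T$. In particular (c) holds.

\emph{Step 2: projectivity.} The manifold $T\times Z$ bounds. This is clear if $\Sigma$ is linear, and otherwise its class has odd order in a $2$-group. Hence $M$ is framed bordant over $T$ to $S$, and $K(M)|_T$ is stably trivial by (S2).

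Let $M_0$ be $M$ with the open cones at the two fixed points of $H$ removed. The pair $(M_0,\Sigma)$ is a finite free $H$-complex whose only homology is the lattice $K(M)$. So $K(M)$ is stably free over $\Z H$. Being projective over all Sylow subgroups, it is projective over $\Z G$.

\emph{Step 3: an isotropic submodule.} We pass from $M'$ to $M$ first by surgeries of dimension at most $l-2$, which do not change $H_l$, and then by simultaneous surgery on a family of $(l-1)$-spheres. Let $X$ be the exterior of this family, and let $J\subset K(M)$ be spanned by the belt spheres. The exact sequence of $(M,X)$ identifies $H_l(X)$ with $J^\perp$. The corresponding sequence before the surgery gives
\[
J^\perp/J\cong H_l(M')=\Ind_H^GK(Z).
\]
The belt spheres are disjoint and bound framed disks in the trace, so $\lambda$ and $\mu$ vanish on $J$. By general position, framed immersed $l$-spheres in $M'$ miss all the surgeries, and they keep their intersections and self-intersections. So this isomorphism preserves $\lambda$ and $\mu$.

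\emph{Step 4: the prime $2$.} Let $T\le D\cong D_b$. Since $G$ is exceptional, $2$ has odd order modulo $b$. No orbit of nontrivial characters of $C_b$ under squaring is therefore closed under inversion. Choosing one orbit from each inverse pair gives an idempotent $f\in\Z_2C_b$ with
\[
f+\bar f=e,\qquad f\bar f=0.
\]
Both $\lambda$ and $\mu$ vanish on $fK(Z)_2$, which is thus a lagrangian in $eK(Z)_2$. Since $G=HD$, the restriction of $J^\perp/J$ to $D$ is $\Ind_{C_b}^DK(Z)$. The inverse image of $\Ind_{C_b}^DfK(Z)_2$ in $e(J^\perp)_2$ is a pure submodule of $eK(M)_2$, of half its rank, on which $\lambda$ and $\mu$ vanish. It is a direct summand, since all lattices over $e\Z_2D$ are projective. So $eK(M)_2$ is hyperbolic, and Lemma \ref{lem:forms} gives (b).
\end{proof}

\begin{proof}[Completion of Proof of Theorem \ref{thm:existence}]
The case $n=2$ is classical, so let $l\ge3$ be odd. Let $\tau_0$ be the sum of $l$ copies of the standard plane representation of $D_k$. Take $c=l$, and let $\Sigma$ be the unit sphere of $\tau_0$. Then \eqref{eq:T} holds, and multiplication by $t$ shows that $\Sigma$ is linear. Proposition \ref{prop:construction} and (S1) give a smooth, orientation-preserving, pseudofree action on a homotopy $n$-sphere that is a framed boundary. Since $n\ge6$ is even, this sphere is diffeomorphic to $S^n$ by \cite[Theorem 5.1]{KM} and the $h$-cobordism theorem.
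\end{proof}

\begin{remark}
Edmonds also asked whether such an action exists on a mod $2$ homology sphere of dimension $n\equiv2\bmod4$, $n>2$. By Proposition \ref{prop:dihedral} the answer is the same as for the sphere.
\end{remark}

\section{Proof of Theorem \ref{thm:reversing}: The orientation-reversing case}

Now $l$ is even. We must find a link $\Sigma$, show that $K(M)$ is stably free, and show that its class in $L^h_0(\Z G,\sigma)$ vanishes. We use the following results on a finite group $\Gamma$; a general reference is \cite{HT}. Put $\Wh'(\Gamma)=\Wh(\Gamma)/SK_1(\Z\Gamma)$, and let $L'$ denote the corresponding weakly simple surgery groups.

\begin{enumerate}[(L1)]
\item The kernel of the multisignature on $L'_0(\Z\Gamma,w)$ or $L^h_0(\Z\Gamma,w)$ is a finite $2$-group \cite{WallVI}.
\item The group $L^h_0(\Z\Gamma,w)_{(2)}$ is detected on $2$-hyperelementary subgroups. For $w=1$, $L^h_0(\Z\Gamma)$ is the inverse limit over the subgroups that are $2$-hyperelementary or $p$-elementary with $p$ odd \cite{Dress, HTW}.
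\item If $|\Gamma|$ is odd, the odd-dimensional groups $L^h_*(\Z\Gamma)$ vanish \cite{Bak}.
\item $\Wh'(\Gamma)$ is torsion-free, and the untwisted involution acts trivially on it \cite{WallUnits}. By the Rothenberg sequence, a class in $L_0^h$ lifts to $L_0'$ if and only if its discriminant in $\Wh'(\Gamma)$ has the form $y+\bar y$.
\item If $\Gamma=\Gamma_1\times\Gamma_2$ with $|\Gamma_1|$ odd, then $L'_0(\Z\Gamma,w)$ is the direct sum of $L'_0(\Z\Gamma_2,w)$ and a torsion-free group \cite[\S2.4]{WallVI}, \cite[\S12]{HT}.
\end{enumerate}

\subsection{The finiteness obstruction}
Let $G$ be any periodic group with $4\nmid|G|$. Its Sylow subgroups are cyclic, so $G=A\rtimes B$ with $A$ and $B$ cyclic of coprime orders and $|A|$ odd \cite[\S5.4]{Wolf}. Let $B_0$ be the kernel of the action on $A$, and put $d=|B:B_0|$. From $H^{2l}(G;\Z)=H^{2l}(A;\Z)^B\oplus H^{2l}(B;\Z)$ we see that the period is $2d$. Let $\pi$ be the set of primes dividing $|B|$ but not $|B_0|$.

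Let $\xi$ be a $B$-invariant sum of $l$ faithful characters of $A$; such a sum exists exactly when $d\mid l$. Let $\psi$ be a faithful character of $B$, regarded also as a character of $G$. Define $\kappa\in H^n(G;\Z)$ to restrict to the Euler class of $\xi$ on $A$ and to that of $l\psi$ on $B$. Put
\[
U=\bigoplus_\chi\Ind_{A\times B_0}^G(\chi\otimes\psi),
\]
with one $\chi$ for each $B$-orbit in $\xi$, counted with multiplicity.

The group $A\times B_0$ acts freely on the unit sphere $S(U)$ and contains every element of prime order outside $\pi$. So the isotropy groups of $S(U)$ are $\pi$-groups.

At primes outside $\pi$ the Euler class of $U$ agrees with $\kappa$. This is clear on $A$. If $P$ is a Sylow subgroup of $B$ with $P_0=P\cap B_0\ne1$, then $U|_P$ is a multiple of $\bigoplus\psi^i$, where $i$ runs over the residues modulo $|P|$ that are congruent to $1$ modulo $|P_0|$. These residues form a group of odd order, so their product is $1$.

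The next lemma is a form of Wall's finiteness results for metacyclic groups \cite{WallPeriodic}. We prove it because we need this particular $k$-invariant.

\begin{lem}\label{lem:finite}
Let $\mathcal P$ be a finite projective $\Z G$-complex whose homology is the trivial module $\Z$ in degrees $0$ and $n-1$, and zero otherwise, with $k$-invariant $\pm\kappa$. Then its Euler characteristic $o(\mathcal P)\in\widetilde K_0(\Z G)$ is zero.
\end{lem}

\begin{proof}
Every subgroup is conjugate to some $A'\rtimes B'$ with $A'\le A$ and $B'\le B$, and the hypotheses pass to such subgroups. By induction, $o(\mathcal P)$ restricts to zero on all proper subgroups. If $\pi$ is empty, $\mathcal P$ is equivalent to the finite free complex $C_*(S(U))$ and we are done.

Otherwise let $E$ be the order complex of the nontrivial $\pi$-subgroups. For any such subgroup $Q$, the relations $Q'\le Q'Q\ge Q$ contract $E^Q$, as in Quillen's argument for $p$-subgroups. The isotropy groups of $E$ are proper, since a normal $\pi$-subgroup would centralize $A$ and so lie in $A\times B_0$. Attach free cells to $E$ until its reduced homology is a single lattice $I$.

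For $p\in\pi$, a Sylow $p$-subgroup has contractible singular set in $E$, so $I$ is projective over it. Hence $\operatorname{Ext}^n_{\Z G}(I,I)$ has no $\pi$-torsion, and $\kappa$ and the Euler class of $U$ have the same image in it. Therefore $I\otimes\mathcal P$ and $I\otimes C_*(S(U))$ are isomorphic in the derived category.

The latter complex is, up to a shift, the mapping cone of $E\times S(U)\to S(U)$. This projection is a homotopy equivalence on the fixed sets of all nontrivial subgroups, so its cone is equivalent to a finite free complex. Thus $o(I\otimes\mathcal P)=0$, and
\[
o(\mathcal P)=o(C_*(E)\otimes\mathcal P)=\sum_\delta(-1)^{\dim\delta}\Ind_{G_\delta}^G\Res_{G_\delta}^G o(\mathcal P)=0,
\]
where $\delta$ runs over the orbits of cells of $E$.
\end{proof}

\subsection{The link}
From now on $G=H\rtimes T$ is exceptional, with $T\le B$ and $d\mid l$. Since $t$ is not central, $2\in\pi$. An odd prime in $\pi$ gives a noncyclic subgroup of odd order $pq$. So $\pi=\{2\}$ when all such subgroups are cyclic. Also $\pi=\{2\}$ when $n=4$, since the primes in $\pi$ divide $d$.

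Write $g=g_\pi g_{\pi'}$ for the decomposition into commuting $\pi$- and $\pi'$-parts, and set
\[
\tau_0(g)=\psi(g_\pi)\operatorname{tr}(g_{\pi'}\mid U).
\]
On each cyclic subgroup $C$ this class function is the character of a free complex representation $W_C$ of dimension $l$. Elementary subgroups of $G$ are cyclic, so $\tau_0$ is a virtual complex representation by Brauer's characterization of characters. On a Sylow subgroup $P$, the Euler class of $W_P$ is $\kappa|_P$. As a real representation $\tau_0|_T=n\sigma$, so $\tau=\tau_0+\sigma-1$ satisfies \eqref{eq:T}.

Frame $S(W_C)$ as the boundary of the disk, using a complex linear identification of $W_C$ with $\tau_0|_C$. The automorphism group of a complex representation is connected. So these framings are canonical, and are compatible with restriction and with conjugation in $G$.

Let $\Gamma\le H$, and let $V$ be a connected free framed $\Gamma$-bordism between homotopy spheres $\Sigma_0$ and $\Sigma_1$ of dimension $n-1$. Since $\Sigma_0/\Gamma\to B\Gamma$ is $(n-1)$-connected, $V/\Gamma$ retracts to $\Sigma_0/\Gamma$ over $B\Gamma$. This gives a degree one normal map to $\Sigma_0/\Gamma\times I$ that is a homotopy equivalence on both ends. Let $\theta(V)\in L_0^h(\Z\Gamma)$ be its surgery obstruction. It is additive under composition, and natural under restriction and conjugation. When $V$ is $(l-1)$-connected it is the class of the form on $H_l(V)$.

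\begin{lem}\label{lem:self}
If $C\le H$ is cyclic and both ends of $V$ are $S(W_C)$, then $\theta(V)=0$.
\end{lem}

\begin{proof}
On the far end the retraction is a degree one self-map of a lens space inducing the identity on $\pi_1$, so it is homotopic to the identity. Hence $\theta(V)$ lifts to $L'_0(\Z C)$, which is torsion-free by (L5). Its multisignature is that of the closed free $C$-manifold obtained by gluing the ends of $V$. This is a multiple of the regular representation, and it is zero because the manifold is stably parallelizable. Apply (L1).
\end{proof}

Free actions of groups such as $H$ on spheres go back to Petrie \cite{Petrie}. We need a framed version of the almost linear actions of \cite{Madsen}.

\begin{lem}\label{lem:link}
There is a link $\Sigma$ as required in Proposition \ref{prop:construction} such that, for every cyclic $C\le H$, there is a framed $C$-bordism from $\Sigma$ to $S(W_C)$ with $\theta=0$. If $\pi=\{2\}$, then $\Sigma$ is linear.
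\end{lem}

\begin{proof}
If $\pi=\{2\}$, then $\tau_0|_H=U|_H$ is free and we take $\Sigma=S(U)$. So assume $n>4$.

By the transfer property, the stable element theorem for Mackey functors applies to $\Omega_{n-1}(-;\tau_0)$. As the Sylow subgroups are cyclic, it identifies $\Omega_{n-1}(H;\tau_0)$ with the inverse limit over cyclic subgroups. So there is a unique class $x$ restricting to $[S(W_C)]$ for every $C$. Uniqueness gives $t_*x=x$.

Let $N$ represent $x$. By Lemma \ref{lem:finite} and Swan's realization theorem \cite{Swan}, there is a finite Poincar\'e complex $X$ with fundamental group $H$, universal cover homotopy equivalent to $S^{n-1}$, and $k$-invariant $\kappa|_H$. The fundamental classes of $N/H$ and $X$ have the same image in $H_{n-1}(H;\Z)\cong\Z/|H|$, since on Sylow subgroups both transfer to the class of the same lens space. So $N/H\to BH$ lifts to a map to $X$ of degree congruent to $1$ modulo $|H|$. Altering it on a disk makes the degree $1$. It is a normal map, because the stable normal bundle comes from $BH$. By (L3), $x$ is represented by a homotopy sphere $\Sigma'$.

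For each cyclic $C$ choose a framed $C$-bordism $V_C$ from $\Sigma'$ to $S(W_C)$. By Lemma \ref{lem:self}, $\theta(V_C)$ is independent of the choice, so these classes are compatible under restriction and conjugation. All $2$-hyperelementary and elementary subgroups of $H$ are cyclic. By (L2) the classes are therefore the restrictions of one element of $L^h_0(\Z H)$. Wall's realization theorem \cite[Theorem 5.8]{WallBook} gives a framed $H$-bordism with this obstruction, from $\Sigma'$ to a homotopy sphere $\Sigma$. Additivity gives the required bordisms with $\theta=0$. The case $C=1$ shows that $\Sigma$ is framed $h$-cobordant to the standard sphere, so it bounds a framed disk.
\end{proof}

\subsection{The surgery obstruction}

\begin{lem}\label{lem:detect}
An element $\theta\in L^h_0(\Z G,\sigma)$ is zero if it restricts to zero on all cyclic subgroups of $H$ and on all subgroups $D_b$, $b\ge1$, containing $T$.
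\end{lem}

\begin{proof}
An irreducible complex representation $\rho$ carries a signature only if $\rho\otimes\sigma\cong\rho$. It is then induced from $H$, and the signature can be read from $\theta|_H$. The multisignature of $\theta|_H$ is a virtual character that vanishes on all cyclic subgroups. So $\theta$ is $2$-primary torsion by (L1). By (L2) we may now assume that $G=C_a\times D_b$, with $H=C_a\times C_b$ cyclic of odd order.

Let $\alpha$ be the automorphism $g\mapsto\sigma(g)g$ of $\Z G$. By (L4) the twisted involution acts on $\Wh'(G)$ as $\alpha$. Also $\Ind_H^G\Res_H^G=1+\alpha$. Let $\Delta=\alpha\Delta$ be the discriminant of a form representing $\theta$. Since $\theta|_H=0$, we have $\Res\Delta=2v$ for some $v\in\Wh'(H)$. Then $2\Delta=\Ind\Res\Delta=2\Ind v$. As these groups are torsion-free, $\Delta=\Ind v$ and $v$ is invariant under $t$.

Represent $v$ by a unit $u$ of $\Z H$. Then $tut^{-1}=hu$ for some $h\in H$; there is no sign, by augmentation. The unit group of $\F_2H$ has odd order. So for a suitable odd $m$, the unit $u^m$ is central in $\Z G$ and congruent to $1$ modulo $2$. Put
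\[
y=1+\frac{(u^m-1)(1+t)}2\in\Z G.
\]
This is a unit, whose inverse is obtained by replacing $u$ with $u^{-1}$, and $y\,\alpha(y)=u^m$. Thus both $m\Delta$ and $2\Delta$ lie in the image of $1+\alpha$, and so does $\Delta$.

By (L4), $\theta$ lifts to $L'_0(\Z G,\sigma)$. The lift is torsion by (L1), so (L5) shows that $\theta$ is induced from a $2$-primary torsion element $\theta_1\in L^h_0(\Z D_b,\sigma)$. Restricting to $D_b$ gives $a\theta_1=0$. Since $a$ is odd, $\theta_1=0$.
\end{proof}

\begin{proof}[Completion of Proof of Theorem \ref{thm:reversing}]
Apply Proposition \ref{prop:construction} to the link of Lemma \ref{lem:link}. Write $K=K(M)$, and let $M_0$ be the complement of the two open cones. This is a compact free $G$-manifold with homology $\Z$, $K$, $\Z$ in degrees $0$, $l$, $n-1$. The action on the last group is trivial, because $t$ both reverses orientation and interchanges the boundary components.

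Since $K$ is projective, there is a chain map from $K$, placed in degree $l$, to $C_*(M_0)$ inducing the identity on $H_l$. Let $\mathcal P$ be its mapping cone. Over $H$ it is equivalent to $C_*(\Sigma)$, and hence over each odd Sylow subgroup $P$ to $C_*(S(W_P))$, compatibly with orientations. Over $T$ its $k$-invariant is the nonzero element of $H^n(T;\Z)$, because $\mathcal P$ is a finite projective complex. So its $k$-invariant is $\pm\kappa$. By Lemma \ref{lem:finite}, $[K]=\pm o(\mathcal P)=0$.

Thus $K$ is stably free and defines $\theta\in L_0^h(\Z G,\sigma)$. By Proposition \ref{prop:construction}, $\theta$ vanishes on the subgroups $D_b$ containing $T$. Over a cyclic subgroup $C\le H$, the manifold $M_0$ is a framed bordism between $\Sigma$ and $t_*\Sigma$. Both ends are joined to $S(W_C)$ by bordisms with zero obstruction, by Lemma \ref{lem:link} for $C$ and for $t^{-1}Ct$. Additivity and Lemma \ref{lem:self} give $\theta|_C=0$. Hence $\theta=0$ by Lemma \ref{lem:detect}.

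By (S1) we obtain a pseudofree action on a homotopy $n$-sphere, which is homeomorphic to $S^n$. The two cones are disks, so the action is tame. If the subgroups of odd order $pq$ are cyclic, then $\Sigma$ is linear and the action is locally linear. If also $n>4$, the action is smooth and the homotopy sphere is a framed boundary. It is then the standard sphere, as in the proof of Theorem \ref{thm:existence}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
A free representation $W$ of dimension at least $3$ gives the action on $S(W\oplus\R)$. Groups with more than one involution are covered by Theorem \ref{thm:main}. It remains to find a free representation of a group $G$ with at most one involution that acts locally linearly and pseudofreely, but not freely, on $S^n$.

If $n$ is odd, then $G^+$ acts freely and every other element has fixed points. Every element outside $G^+$ is then an involution, so $G=C_2$. If $n$ is even, the orbit count of Section 2 shows that $G^+$ fixes a point, so it has a free representation $W$. If $G^+$ contains all elements of prime order, then $\Ind_{G^+}^GW$ is free. Otherwise $G=G^+\times C_2$ with $|G^+|$ odd, and we let $C_2$ act on $W$ by $-1$.
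\end{proof}

\end{document}
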